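\documentclass[10pt, leqno]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm,enumitem,hyperref}

\swapnumbers
\allowdisplaybreaks

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Problem}[Lemma]{Problem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\Clos}{Clos}
\DeclareMathOperator{\Der}{D}
\newcommand{\Real}[1]{\mathbf{R}^{#1}}
\newcommand{\Half}{\mathbf{R}^{n+1}_{+}}
\newcommand{\Haus}[1]{\mathscr{H}^{#1}}

\title{Uniqueness of immersed hypersurfaces with constant $k$-th mean curvature and spherical boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact connected hypersurface immersed in $\Real{n+1}$, with constant $k$-th mean curvature for some $2\le k\le n$ and bounded by a round sphere, is a spherical cap or a flat disc. Nothing is assumed on its topology, its self-intersections or its position with respect to the hyperplane of the boundary. The statement is false for $k=1$, and for $k\geq 2$ it was known for embedded hypersurfaces. We also remove embeddedness from the corresponding theorem for capillary hypersurfaces in a half-space. Our rigidity argument is a new sharp inequality of Heintze--Karcher type for hypersurfaces with planar boundary, which requires no condition on the contact angle. The same inequality gives an explicit stability estimate and a characterization of truncated balls among arbitrary convex bodies with a round facet.
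\end{abstract}

\section{Introduction}

\subsection*{Background}

The spherical cap problem asks whether a compact hypersurface with constant curvature which spans a round sphere of codimension two must be a piece of a sphere or of a hyperplane. For the mean curvature $H_1$ some further hypothesis is necessary, since Kapouleas \cite{Kap} constructed immersed surfaces of every genus $g\geq 3$ with constant mean curvature and circular boundary. The answer is positive for embedded surfaces transversal to the plane of the circle along the boundary, by work of Brito, Sa Earp, Meeks and Rosenberg \cite{BEMR}. It is also positive for immersed discs, by a recent theorem of Espinar \cite{Esp}; see also Maximo and Nunes \cite{MN}.

For the higher order mean curvatures $H_k$, $k\ge2$, which include the scalar curvature, Al\'ias and Malacarne \cite{AM} proved that spherical caps and flat discs are the only \emph{embedded} solutions. Related results are due to Rosenberg \cite{Rosenberg} and to Al\'ias, de Lira and Malacarne \cite{ALM}. The situation is similar if one prescribes the contact angle instead of the boundary: Jia, Wang, Xia and Zhang \cite{JWXZ} proved that \emph{embedded} capillary hypersurfaces in a half-space with constant $H_k$ are spherical caps. In these arguments embeddedness provides an enclosed region.

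For closed hypersurfaces Ros \cite{Ros} observed that an immersed region serves equally well. Gromov \cite{Gro} constructed such a region, by slicing with parallel hyperplanes, when sufficiently many principal curvatures are nonnegative. F.~Li \cite{Li} recently combined filling theorems with Ros's argument to study Yau's problem on closed immersed hypersurfaces with constant scalar curvature. Immersed hypersurfaces with nonnegative first Newton transformation, a class containing all closed ones with constant $H_k$ for $k\geq2$, are the subject of a subsequent preprint of You and Zhang \cite{YZ}. We claim no novelty for closed hypersurfaces or for the slicing method.

Our starting point is the paper of Santilli \cite{San}, which develops the method of Heintze--Karcher \cite{HK} and Montiel--Ros \cite{MR} for singular sets. There the volume of a region is estimated by an integral over the balls touching its boundary from inside. Singular points which these balls do not reach play no role, and the Newton--Maclaurin inequalities turn a condition on $H_k$ into the equality case. We apply this idea to a region with an edge and a flat face, choosing the balls so that they never reach the edge.

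\subsection*{Results of the present paper}

Throughout, $n\geq2$. A \emph{hypersurface} is a smooth immersion $f:M\to\Real{n+1}$ of a compact $n$-manifold with boundary, together with a unit normal field $\nu$. The results recalled above leave the following question open.

\begin{Problem}\label{problem}
Let $2\le k\le n$. Is there a connected hypersurface with constant $H_k$ which spans a round $(n-1)$-sphere and is neither a spherical cap nor a flat disc?
\end{Problem}

We show that the examples of Kapouleas have no such analogue. Write $x=(x',z)\in\Real{n}\times\mathbf{R}$, $e=(0,1)$, $\Pi=\{z=0\}$ and $\Half=\{z\ge0\}$. We say that $f$ \emph{rests on $\Pi$} if $\partial M\neq\varnothing$, $f(M)\subseteq\Half$, $f^{-1}(\Pi)=\partial M$ and $f$ is transversal to $\Pi$.

\begin{Theorem}\label{main}
Suppose $2\le k\le n$ and $f:M\to\Real{n+1}$ is a connected hypersurface with constant $H_k$.
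\begin{enumerate}[label=\textup{(\alph*)}]
\item If $f$ maps $\partial M$ diffeomorphically onto a round $(n-1)$-sphere, then $f$ is an embedding onto a spherical cap or a flat disc.
\item If $f$ rests on $\Pi$ and $\nu\bullet e$ is constant on $\partial M$, then $f$ is an embedding onto a spherical cap.
\end{enumerate}
\end{Theorem}

In (a) the hypersurface may a priori cross the hyperplane of its boundary. In (b) the boundary may a priori be disconnected and have self-intersections.

To state the underlying inequality we need a notion of enclosed region. A \emph{drop} is a compact $(n+1)$-manifold with corners $X$, whose boundary consists of two compact faces $M$ and $D$ meeting along $\partial M=\partial D\neq\varnothing$, together with an immersion $F:X\to\Half$ such that $F^{-1}(\Pi)=D$. We give $X$ the induced flat metric and $M$ the exterior normal. We denote by $\bm{\delta}$ the distance in $D$ from $\partial D$. Mean curvatures are normalized to equal $1$ on the unit sphere.

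\begin{Theorem}\label{HK}
If $X$ is a drop with $H_1>0$ on $M$, then
\begin{equation}\label{HK eq}
\int_X z\,d\Haus{n+1}+\frac12\int_D\bm{\delta}^2\,d\Haus{n}\;\le\;\frac1{n+1}\int_M\frac{z}{H_1}\,d\Haus{n}.
\end{equation}
If $M$ is connected, equality holds if and only if $F|M$ is an embedding onto a spherical cap.
\end{Theorem}

This leads to a quantitative form of Theorem \ref{main}(a). Here $\mathring A$ is the traceless second fundamental form and $\omega_n$ is the volume of the unit ball of $\Real{n}$.

\begin{Theorem}\label{stability}
Suppose $2\le k\le n$ and $f:M\to\Real{n+1}$ is a connected hypersurface with constant $H_k$ which rests on $\Pi$. Suppose that $f$ maps $\partial M$ diffeomorphically onto the connected boundary of a compact domain $K\subseteq\Pi$, with
\[
\Pi\cap\mathbf{B}(0,R_1)\subseteq K\subseteq\mathbf{B}(0,R_2).
\]
Then, for the appropriate choice of $\nu$, we have $H_1>0$, $H_2>0$ and
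\begin{equation}\label{stability eq}
\int_M\frac{z\,|\mathring A|^2}{H_1H_2}\,d\Haus{n}\le\frac{n(n-1)\,\omega_n}{n+2}\big(R_2^{n+2}-R_1^{n+2}\big).
\end{equation}
\end{Theorem}

We comment on the ingredients and on their relation with earlier work.
\begin{itemize}
\item The contact angle does not appear in \eqref{HK eq}, and caps of all angles are extremal. The capillary inequality of \cite{JWXZ} depends on an angle, which is unknown in Problem \ref{problem}. Weighted Heintze--Karcher inequalities go back to Brendle \cite{Bre}, and linear weights, together with the matching conformal vector fields, were used by Wang and Xia \cite{WX} for free boundary hypersurfaces in a ball. The new feature of \eqref{HK eq} is the integral over $D$. It comes from inflating spherical caps over all the round discs contained in $D$.
\item The constant in \eqref{stability eq} depends only on $n$. No bound on the curvature or the area of $M$ or $\partial M$ is required.
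\item The drop is constructed in Section \ref{section filling} by Gromov's slicing method. We need a version for hypersurfaces with boundary in which only the horizontal slices are assumed to be mean convex, and we prove it in full.
\item Theorems \ref{main}(b), \ref{HK} and \ref{stability} do not use reflections. Moving planes enter only in Theorem \ref{half space}, where we show that for a strictly convex boundary with $n$ orthogonal hyperplanes of symmetry, such as an ellipsoid, the hypothesis of resting on $\Pi$ is automatic.
\end{itemize}

Finally, in Theorem \ref{convex} we use the same covering argument to extend Schneider's characterization of the ball by curvature measures \cite{Sch79} to convex bodies with a round facet.

\paragraph{Additional note.} We do not know whether the symmetry hypothesis can be removed from Theorem \ref{half space}.

\section{Preliminaries}

\subsection*{Notation and basic concepts}

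The inner product is denoted by $\bullet$ and closed balls by $\mathbf{B}(a,r)$. We identify $\Pi$ with $\Real{n}$ and call \emph{horizontal} whatever is parallel to $\Pi$. Functions and vector fields on $\Real{n+1}$ are pulled back by immersions without change of notation. Integrals refer to the induced metrics, and we omit the measure when it is clear. A convex body is called \emph{regular} if its boundary is smooth with positive principal curvatures.

Let $F:X\to Y$ be a continuous and locally injective map of metrizable spaces. A \emph{lift} of a continuous map $c:Q\to Y$, with $Q$ metrizable, is a continuous map $j:Q\to X$ with $F\circ j=c$. A \emph{section} is a lift of an inclusion. We use two elementary facts.
\begin{enumerate}[label=(L\arabic*)]
\item The set where two lifts agree is open and closed.
\item If a lift is defined on a compact set $Q_0\subseteq Q$ and $F$ is a local homeomorphism at each of its values, then it extends to a neighbourhood of $Q_0$.
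\end{enumerate}
When we consider flows on a manifold with boundary or corners immersed in $\Real{n+1}$, we regard it as a subset of a slightly larger immersed manifold without boundary.

\begin{Lemma}\label{counting}
Suppose $K\subseteq\Real{n}$ is a compact domain with smooth connected boundary, $Y$ is a compact $n$-manifold and $G:Y\to\Real{n}$ is an immersion which maps $\partial Y$ diffeomorphically onto $\partial K$. Then $G$ is a diffeomorphism onto $K$.
\end{Lemma}

\begin{proof}
The number of preimages is constant on each of the two components of $\Real{n}\setminus\partial K$, and it vanishes on the unbounded one. Since $G$ is open on the interior of $Y$, it maps this interior into the interior of $K$. Hence a point of $\partial K$ has exactly one preimage. By compactness and local injectivity, nearby points have at most one. Thus the number of preimages equals $1$ on $K$.
\end{proof}

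\subsection*{Higher order mean curvatures}

Let $A=\Der\nu$ be the shape operator of a hypersurface and $\kappa_1\le\dots\le\kappa_n$ its eigenvalues. We define $H_j$ so that $\binom njH_j$ is the $j$-th elementary symmetric function of the $\kappa_i$. Then $|\mathring A|^2=n(n-1)(H_1^2-H_2)$. The Newton transformations are $T_0=I$ and $T_j=\binom njH_jI-AT_{j-1}$.

We recall some classical facts, see \cite{Gar}, \cite{CNS} and \cite{Rei}. The set $\mathcal{G}_k$ of symmetric matrices with $H_1,\dots,H_k>0$ is a convex cone, and it is the component of $\{H_k>0\}$ containing the positive definite matrices. On $\mathcal{G}_k$ the transformations $T_0,\dots,T_{k-1}$ are positive definite, and Newton's inequalities give
\begin{equation}\label{Newton}
\frac{H_{k-1}}{H_k}-\frac1{H_1}\;\ge\;\frac{H_1}{H_2}-\frac1{H_1}=\frac{|\mathring A|^2}{n(n-1)H_1H_2}\qquad\text{if $k\geq2$}.
\end{equation}
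On every hypersurface $T_{k-1}$ is divergence free, $\trace T_{k-1}=k\binom nkH_{k-1}$ and $\trace(T_{k-1}A)=k\binom nkH_k$. Therefore, if $Y$ is a vector field on $\Real{n+1}$ such that the symmetric part of $\Der Y$ is $\varphi I$, its tangential part $Y^\top$ satisfies
\begin{equation}\label{div}
\divergence(T_{k-1}Y^\top)=k\tbinom nk\big(\varphi H_{k-1}-H_k\,Y\bullet\nu\big).
\end{equation}
This applies, with $\varphi=z$, to
\[
Y_R(x)=z\,x+q_R(x)\,e,\qquad q_R(x)=\tfrac12(R^2-|x|^2).
\]
Notice that $Y_R=q_Re$ on $\Pi$. For a drop the divergence theorem gives
\begin{equation}\label{flux}
\int_MY_R\bullet\nu=(n+1)\int_Xz+\int_Dq_R .
\end{equation}
We also record that
\begin{equation}\label{disc}
\int_{\Pi\cap\mathbf{B}(0,R)}q_R=\frac{n+1}2\int_{\Pi\cap\mathbf{B}(0,R)}(R-|x|)^2=\frac{\omega_nR^{n+2}}{n+2}.
\end{equation}

The next three lemmas are standard. The formula in \ref{Minkowski}(2) can be found in \cite{WWX}.

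\begin{Lemma}\label{admissible}
Suppose $2\le k\le n$ and $f$ is a connected hypersurface with constant $H_k$, $f(\partial M)\subseteq\Pi$ and $f(M)\not\subseteq\Pi$. Then, after possibly replacing $\nu$ by $-\nu$, we have $A\in\mathcal{G}_k$ everywhere. Moreover the second fundamental form has positive trace on every tangent $(n-1)$-plane.
\end{Lemma}

\begin{proof}
For a suitable $L$ with $|L|$ large, $|f|^2+2Lz=|f+Le|^2-L^2$ attains its maximum at an interior point. There $A$ is definite, and we choose $\nu$ so that it is positive definite. Then $H_k$ is a positive constant and $A\in\mathcal{G}_k$ by connectedness. The trace on the tangent $(n-1)$-plane orthogonal to a unit tangent vector $v$ is $T_1v\bullet v>0$.
\end{proof}

\begin{Lemma}\label{Minkowski}
Suppose $f$ rests on $\Pi$, $1\le k\le n$ and $A\in\mathcal{G}_k$ everywhere.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $|f|\le R$ on $\partial M$, then $\int_MzH_{k-1}\le\int_MH_k\,Y_R\bullet\nu$. Equality holds if $|f|=R$ on $\partial M$.
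\item If $\nu\bullet e$ equals a constant $c$ on $\partial M$, then $\int_M(1-c\,\nu\bullet e)H_{k-1}=\int_MH_k\,f\bullet\nu$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mu$ be the exterior conormal of $\partial M$. Along $\partial M$ we can write
\[
\nu=\sin\theta\,\eta+\cos\theta\,e,\qquad\mu=\cos\theta\,\eta-\sin\theta\,e,
\]
where $0<\theta<\pi$ and $\eta$ is a horizontal unit vector. Thus $e^\top=-\sin\theta\,\mu$ and
\[
T_{k-1}Y_R^\top\bullet\mu=-q_R\sin\theta\;T_{k-1}\mu\bullet\mu .
\]
Integrating \eqref{div} we obtain (1).

For (2) let $U=(\nu\bullet e)f^\top-(f\bullet\nu)e^\top$. The gradients of $\nu\bullet e$ and $f\bullet\nu$ are $Ae^\top$ and $Af^\top$, and $T_{k-1}A$ is symmetric. Hence \eqref{div} gives
\[
\divergence\big(T_{k-1}(f^\top-cU)\big)=k\tbinom nk\big((1-c\,\nu\bullet e)H_{k-1}-H_k\,f\bullet\nu\big).
\]
On $\partial M$ we have $U\bullet\mu=f\bullet\eta$ and $f\bullet\mu=c\,f\bullet\eta$, so $f^\top-cU$ is tangent to $\partial M$. Differentiating $\nu\bullet e=c$ along $\partial M$ shows that $\mu$ is an eigenvector of $A$, hence of $T_{k-1}$. So the boundary term vanishes.
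\end{proof}

\begin{Lemma}\label{umbilic}
A connected hypersurface with $\mathring A=0$ and $H_1>0$ which rests on $\Pi$ is an embedding onto a spherical cap.
\end{Lemma}

\begin{proof}
Its image lies in a sphere $S$ which meets $\Pi$ transversally. The map $f:M\to S\cap\Half$ is a local diffeomorphism of compact manifolds with boundary, hence a covering. The cap $S\cap\Half$ is simply connected.
\end{proof}

\section{Horizontally mean convex hypersurfaces}\label{section filling}

\begin{Definition}
A hypersurface is \emph{horizontally mean convex} if its second fundamental form has positive trace on every horizontal tangent $(n-1)$-plane.
\end{Definition}

At a point where the tangent hyperplane is horizontal this means $\kappa_1+\dots+\kappa_{n-1}>0$, so that $\kappa_n\ge\kappa_{n-1}>0$ there. The next lemma will prevent two sheets from colliding.

\begin{Lemma}\label{two functions}
Suppose $g_1,g_2$ are smooth near $0\in\Real{n}$, $g_i(0)=0$, and $B_i=\Der^2g_i(0)$ has negative trace on every $(n-1)$-plane contained in the kernel of $\ell_i=\Der g_i(0)$. Then $0$ lies in the closure of $\{g_1<0\}\cap\{g_2<0\}$.
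\end{Lemma}

\begin{proof}
We find $w,\xi$ such that both functions are negative at $tw+\frac12t^2\xi$ for small $t>0$.

Suppose first that $\ell_1\ne0$ and $\ell_2$ is a negative multiple of $\ell_1$. Rescaling $g_2$ we assume $\ell_2=-\ell_1$. Choose $w\in\ker\ell_1$ with $(B_1+B_2)(w,w)<0$ and $\xi$ with $2\ell_1(\xi)=(B_2-B_1)(w,w)$. Then both functions equal $\frac14t^2(B_1+B_2)(w,w)+o(t^2)$.

In the remaining cases we take $\xi=0$. If $\ell_1$ and $\ell_2$ are both nonzero, choose $w$ with $\ell_1(w)<0$ and $\ell_2(w)<0$. If exactly one vanishes, say $\ell_1$, then the nonempty open symmetric set $\{w:B_1(w,w)<0\}$ contains a vector with $\ell_2(w)<0$. If both vanish, fix an $(n-1)$-plane $P$. It has an orthonormal basis on which $B_1(w,w)$ is constant, hence negative: choose a unit vector where $B_1$ equals the mean of its eigenvalues on $P$, and proceed by induction. One of the basis vectors also satisfies $B_2(w,w)<0$.
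\end{proof}

\begin{Theorem}\label{filling}
Suppose $f:N\to\Real{n+1}$ is a horizontally mean convex hypersurface and $z<t_0$ on $\partial N$.

Then there exist an $(n+1)$-manifold $X$ with boundary $N\cap\{z>t_0\}$ and a proper immersion $F:X\to\{z>t_0\}$ with bounded image, such that $F=f$ on $\partial X$ and $\nu$ is the exterior normal.
\end{Theorem}

\begin{proof}
On $N\times[-1,4]$ define $c(x,s)=f(x)-\epsilon s\,\nu(x)$ and $v=z\circ c$. We fix $\epsilon>0$ so small that $c$ is an immersion, every $c(\cdot,s)$ is horizontally mean convex, and $v<t_0$ on $\partial N\times[-1,4]$. Let $A_s$ be the second fundamental form of $c(\cdot,s)$, and put
\[
C(t,a)=\{0\le s<a,\ v>t\}\qquad\text{for $t\ge t_0$ and $0<a\le3$}.
\]
A \emph{$(t,a)$-filling} consists of an $(n+1)$-manifold with boundary $X$, a proper immersion $F:X\to\{z>t\}$ with bounded image, and an open embedding $j:C(t,a)\to X$ which lifts $c$ and maps $C(t,a)\cap\{s=0\}$ onto $\partial X$. For large $t$ the empty set is a $(t,3)$-filling. We have to construct a $(t_0,1)$-filling.

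Let $\phi_\tau$ be the local flow of the pull-back of $e$ by $c$. Choose $\tau_0>0$ so that, for $|\tau|\le\tau_0$, the map $\phi_\tau$ is defined on $\{0\le s\le3,\ v\ge t_0\}$ and changes $s$ by less than $1/2$ there.

\medskip
\textbf{Claim 1.} \emph{If there is a $(t,3)$-filling, $0<\tau\le\tau_0$ and $t-\tau\ge t_0$, then there is a $(t-\tau,1)$-filling.}

Define $\beta=\min\{s\circ j^{-1},2\}$ on the image of $j$, and $\beta=2$ elsewhere on $X$. The map $c$ is proper from $\{0\le s\le2,\ v>t\}$ to $\{z>t\}$, so the image of this set under $j$ is closed in $X$. Hence $\beta$ is continuous. Let
\[
X_1=X\cap\{\beta>1\},\qquad X_2=C(t-\tau,3)\cap\{s\circ\phi_\tau<2\}.
\]
Let $X'$ be obtained by gluing these manifolds along the diffeomorphism
\[
j\circ\phi_\tau:X_2\cap\{s\circ\phi_\tau>1\}\to X_1\cap\{\beta<2\}.
\]
The maps $F-\tau e$ on $X_1$ and $c$ on $X_2$ define an immersion $F':X'\to\{z>t-\tau\}$ with bounded image. The functions $\beta$ and $s\circ\phi_\tau$ define a continuous function $\beta'$ on $X'$ with $X_1=\{\beta'>1\}$ and $X_2=\{\beta'<2\}$. Two points which are not separated by $\beta'$ lie in the same $X_i$, so $X'$ is Hausdorff. The map $F'$ is proper because it is proper on $\{\beta'\ge3/2\}$ and on $\{\beta'\le3/2\}$. Finally $C(t-\tau,1)\subseteq X_2$, and $\partial X'=X_2\cap\{s=0\}$. This proves Claim 1.

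\medskip
Now fix $t'>t\ge t_0$ and define
\[
Q_b=\{0\le s\le b,\ v\ge t'\},\qquad Q_b^-=Q_b\cap\{s<b\}.
\]

\textbf{Claim 2.} \emph{If $0<b\le 3$, every point $p=(x_0,b)\in Q_b$ has arbitrarily small neighbourhoods $U$ such that $U\cap Q_b^-$ is nonempty and connected.}

This is clear if $v(p)>t'$, or if $dv$ and $ds$ are independent at $p$. Otherwise $\nu(x_0)=\pm e$, and near $p$ the set $\{v=t'\}$ is a graph $s=\gamma(x)$ with $\gamma(x_0)=b$ and $d\gamma(x_0)=0$.

If $\nu(x_0)=e$, then $Q_b^-=\{s<b,\ s\le\gamma(x)\}$ near $p$. This set has nonempty connected intersection with $V\times(b-r,b+r)$ whenever $V$ is a small connected neighbourhood of $x_0$ on which $|\gamma-b|<r/2$.

If $\nu(x_0)=-e$, then $Q_b^-=\{\gamma(x)\le s<b\}$ near $p$, and $\Der^2\gamma(x_0)=-\epsilon^{-1}A_b$ has at least two negative eigenvalues. By the Morse lemma with parameters there are coordinates $(\xi,w)\in\Real{n-2}\times\Real{2}$ centred at $x_0$ in which $\gamma-b=g(\xi)-|w|^2$, with $g(0)=0$. Given a small $r>0$, choose $0<r'\le r$ so that $|g(\xi)|<r^2/2$ for $|\xi|<r'$, and let
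\[
U=\{|\xi|<r',\ |w|<r,\ |s-b|<2r^2\}.
\]
Then $U\cap Q_b^-$ is the union of the intervals $[\gamma,b)$ over the set
\[
\{|\xi|<r',\ g(\xi)<|w|^2<r^2\}.
\]
This set is nonempty and connected, because increasing $|w|$ joins each of its points to the connected set $\{|\xi|<r',\ r^2/2<|w|^2<r^2\}$. Claim 2 follows.

\medskip
\textbf{Claim 3.} \emph{If there is a $(t,1)$-filling, then there is a $(t',3)$-filling.}

Call $b\in[1/2,3]$ \emph{good} if $j|Q_{1/2}$ extends to an injective lift $j_b:Q_b\to X$ of $c$. By injectivity, such a lift maps the points with $s>0$ into the interior of $X$, and it is a local diffeomorphism on $C(t',b)$. So it suffices to prove that $3$ is good and to restrict $F$ to $X\cap\{z>t'\}$.

The extension is unique. Indeed, by (L1) the set where two extensions differ is compact and open in $Q_b$. By Claim 2 the function $s$ cannot attain a minimum on it, so it is empty.

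Suppose $b<3$ is good. Applying (L2) to $j_b$ on $Q_b\cap\{s=b\}$, we extend $j_b$ to $Q_{b'}$ for some $b'>b$. The extension is locally injective, and it is injective on the compact set $Q_b$. Hence it is injective if $b'$ is close to $b$.

It remains to prove that the supremum $b>1/2$ of the good numbers is good. By uniqueness we have an injective lift $j_b$ on $Q_b^-$. Let $p\in Q_b$ with $s(p)=b$. The fibre of $F$ over $c(p)$ is finite. Choose disjoint open neighbourhoods of its points on which $F$ is an embedding. By properness they cover the preimage of a neighbourhood of $c(p)$. By Claim 2, for a suitable $U$ the set $j_b(U\cap Q_b^-)$ lies in only one of them. So $j_b$ has a limit at $p$, and it extends to a lift on $Q_b$.

Suppose $j_b(p_1)=j_b(p_2)$ with $p_1\ne p_2$. We may assume $s(p_1)=b$. If $s(p_2)=0$, then the points of $Q_b^-$ near $p_1$ are mapped into the open set $j(C(t,1/2))$. This contradicts the injectivity on $Q_b^-$.

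Hence $s(p_2)>0$. Let $y=c(p_1)=c(p_2)$, and let $\iota_1,\iota_2$ be local inverses of $c$ with disjoint images and $\iota_i(y)=p_i$. If $\tilde y$ is close to $y$ and
\begin{equation}\label{collision}
\iota_1(\tilde y)\in Q_b^-,\qquad\iota_2(\tilde y)\in Q_b^-,
\end{equation}
then $j_b(\iota_1(\tilde y))=j_b(\iota_2(\tilde y))$, because $F$ is injective near $j_b(p_1)$. This is again impossible, so it suffices to find such points $\tilde y$. If $s(p_2)<b$, they are provided by Claim 2 at $p_1$. If $s(p_2)=b$, we apply Lemma \ref{two functions} to the restrictions of $s\circ\iota_i-b$ to the horizontal hyperplane through $y$. Its hypothesis holds because the Hessian of $s\circ\iota_i$ equals $-\epsilon^{-1}A_b$ on the tangent hyperplane of $c(\cdot,b)$ at $p_i$. This proves Claim 3.

\medskip
As long as $t-t_0>\tau_0$, Claims 1 and 3 turn a $(t,3)$-filling into a $(t-\tau_0/2,3)$-filling. After finitely many steps $0<t-t_0\le\tau_0$, and a last application of Claim 1 completes the proof.
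\end{proof}

\begin{Corollary}\label{drop}
Every horizontally mean convex hypersurface which rests on $\Pi$ is the face $M$ of a drop, with $\nu$ as exterior normal.
\end{Corollary}

\begin{proof}
Attach to $M$ a small collar and extend $f$ to it. By transversality the collar lies in $\{z<0\}$, and by continuity the extension is horizontally mean convex. Apply \ref{filling} with $t_0<0$ close to $0$, and take $F^{-1}(\Half)$.
\end{proof}

\section{Drops}

The following lemma takes the place of the nearest point projection in \cite{San}.

\begin{Lemma}\label{inflation}
Let $X$ be a drop. Suppose $(E_t)_{t\ge0}$ is an increasing family of nonempty compact convex subsets of $\Half$, continuous in the Hausdorff distance and with unbounded union. Suppose $\sigma_0:E_0\to X\setminus M$ is a section of $F$.

Then there exist $T>0$ and a section $\sigma:E_T\to X$ which extends $\sigma_0$ and whose image contains a point $x\in M$. If moreover $E_T=\mathbf{B}(a,r)\cap\Half$ with $r>0$ and $x\notin\partial M$, then
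\begin{equation}\label{contact}
a=F(x)-r\nu(x),\qquad r\kappa_n(x)\le1 .
\end{equation}
\end{Lemma}

\begin{proof}
The map $F:X\setminus M\to\Half$ is a local isometry. By (L2) and the boundedness of $F(X)$, the numbers $t$ for which $\sigma_0$ extends to a section $E_t\to X\setminus M$ form an interval $[0,T)$ with $0<T<\infty$. By (L1) these sections are compatible. They are $1$-Lipschitz for the length metric of $X$, since the sets $E_t$ are convex. Hence they extend to a section on $E_T$, whose image meets $M$ by the definition of $T$.

Under the additional hypothesis, near $F(x)$ the ball lies on the inner side of the sheet of $M$ through $x$ and touches it at $F(x)$. This gives \eqref{contact}.
\end{proof}

For a drop with $H_1>0$ we put
\[
Z=\{(x,r):x\in M\setminus\partial M,\ 0<r\le\kappa_n(x)^{-1}\}.
\]
The inequality of arithmetic and geometric means gives
\begin{equation}\label{AMGM}
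\int_0^{1/\kappa_n}\prod_{i=1}^n(1-r\kappa_i)\,dr\le\int_0^{1/H_1}(1-rH_1)^n\,dr=\frac1{(n+1)H_1},
\end{equation}
and the inequality is strict unless $\kappa_n=H_1$.

\begin{proof}[Proof of Theorem \ref{HK}]
Let $G$ be the disjoint union of the interior of $X$ and of
\[
G_-=\{(p,u)\in D\times\mathbf{R}:-\tfrac12\bm{\delta}(p)^2<u<0\}.
\]
Define $\Lambda:G\to\Real{n}\times\mathbf{R}$ by $\Lambda(y)=(F(y)',\frac12z(y)^2)$ on the interior of $X$, and by $\Lambda(p,u)=(F(p)',u)$ on $G_-$. Its Jacobian is $z$ on the first set and $1$ on the second. By the area formula,
\begin{equation}\label{volume of G}
\int_{\Real{n+1}}\Haus{0}(\Lambda^{-1}(w))\,dw=\int_Xz+\frac12\int_D\bm{\delta}^2 .
\end{equation}
For $(x,r)\in Z$ write $F(x)-r\nu(x)=(a',\zeta)$, and define
\[
\Phi(x,r)=\big(a',\tfrac12(\zeta^2-r^2)\big).
\]

\textbf{Claim 1.} \emph{$\Haus{0}(\Lambda^{-1}(w))\le\Haus{0}(\Phi^{-1}(w))$ for every $w\in\Real{n+1}$.}

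Let $g\in G$ and $\Lambda(g)=w=(a',u)$. Consider the sets
\[
E_\zeta=\Half\cap\{(x',z):|x'-a'|^2+z^2+2u\le2\zeta z\}=\Half\cap\mathbf{B}\big((a',\zeta),\sqrt{\zeta^2-2u}\big).
\]
If $u>0$, we let $\zeta$ run over $[\sqrt{2u},\infty)$. The initial set is $\{F(g)\}$, which we lift to $g$, and none of the sets meets $\Pi$.

If $u<0$, then $g=(p,u)$ and we let $\zeta$ run over $[-\infty,\infty)$, where $E_{-\infty}$ is the closed disc in $\Pi$ with centre $a'$ and radius $\sqrt{-2u}$. This radius is less than $\bm{\delta}(p)$, so the exponential map of $D$ at $p$ lifts the disc to $D\setminus\partial D$. Moreover $E_\zeta\cap\Pi=E_{-\infty}$ for every $\zeta$.

In both cases Lemma \ref{inflation} applies, after a change of parameter. The contact point $x$ does not lie in $\partial M$, because the part of $E_\zeta$ in $\Pi$ is lifted to $D\setminus\partial D$. By \eqref{contact} we obtain $(x,r)\in Z$ with $\Phi(x,r)=w$.

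If two points of $\Lambda^{-1}(w)$ give the same pair $(x,r)$, then the corresponding sections are defined on the same convex set and agree at $F(x)$. They coincide by (L1), and so do the two points. This proves Claim 1.

\medskip
\textbf{Claim 2.} \emph{The Jacobian of $\Phi$ at $(x,r)\in Z$ is $z(x)\prod_{i=1}^n(1-r\kappa_i(x))$.}

Let $\tau_1,\dots,\tau_n$ be orthonormal principal directions at $x$ with $\det(\tau_1,\dots,\tau_n,\nu)=1$, and let $L(v)=(v',\zeta\,v\bullet e)$. Then
\[
\partial_{\tau_i}\Phi=(1-r\kappa_i)L\tau_i,\qquad\partial_r\Phi=-(L\nu+re).
\]
Since $\det L=\zeta$ and $L\tau_i-\tau_i$ is a multiple of $e$,
\[
\det(L\tau_1,\dots,L\tau_n,L\nu+re)=\zeta+r\det(\tau_1,\dots,\tau_n,e)=\zeta+r\,\nu\bullet e=z(x).
\]
This proves Claim 2.

\medskip
Combining \eqref{volume of G}, the two claims, the area formula and \eqref{AMGM}, we obtain
\[
\int_Xz+\frac12\int_D\bm{\delta}^2\le\int_Mz\int_0^{1/\kappa_n}\prod_{i=1}^n(1-r\kappa_i)\,dr\le\frac1{n+1}\int_M\frac z{H_1}.
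\]
If equality holds, then $\kappa_n=H_1$ everywhere and Lemma \ref{umbilic} applies.

Conversely, suppose $M$ is a spherical cap. We may assume that its boundary is the sphere of radius $R$ about $0$ in $\Pi$. By \ref{counting}, $D$ is the corresponding disc. Then \ref{Minkowski}(1) with $k=1$, together with \eqref{flux} and \eqref{disc}, gives equality in \eqref{HK eq}.
\end{proof}

For embedded drops the next inequality and its proof are due to Jia, Wang, Xia and Zhang \cite{JWXZ}. We check that embeddedness is not needed.

\begin{Lemma}\label{capillary HK}
If $X$ is a drop with $H_1>0$ and $\nu\bullet e$ equals a constant $c$ on $\partial M$, then
\[
(n+1)\Haus{n+1}(X)\le\int_M\frac{1-c\,\nu\bullet e}{H_1}.
\]
\end{Lemma}

\begin{proof}
By transversality $|c|<1$. For an interior point $y$ of $X$, apply \ref{inflation} to $E_t=\Half\cap\mathbf{B}(F(y)-tce,t)$ with $\sigma_0(F(y))=y$. We obtain $T>0$ and $x\in M$.

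Suppose $x\in\partial M$. Then $\nu(x)$ lies in the normal cone of $E_T$ at $F(x)$. Since $\nu(x)\ne-e$, the point $F(x)$ lies on the boundary of the ball. Moreover $\nu(x)=\alpha w-\beta e$ with $\alpha>0$ and $\beta\ge0$, where $w=(F(x)-F(y))/T+ce$ is the exterior unit normal of the ball. As $\nu(x)$ is a unit vector, this implies
\[
c=\nu(x)\bullet e\le w\bullet e=c-z(y)/T<c,
\]
which is absurd.

Hence $(x,T)\in Z$ and $F(y)=\Psi(x,T)$, where $\Psi(x,r)=F(x)-r(\nu(x)-ce)$. As before, (L1) shows that distinct points $y$ give distinct pairs. The Jacobian of $\Psi$ on $Z$ is $(1-c\,\nu\bullet e)\prod_{i}(1-r\kappa_i)$. We conclude by the area formula and \eqref{AMGM}.
\end{proof}

\section{Hypersurfaces with constant $k$-th mean curvature}

\begin{proof}[Proof of Theorem \ref{stability}]
By \ref{admissible} and \ref{drop} we may assume that $A\in\mathcal{G}_k$ and that $M$ is a face of a drop $X$. By \ref{counting} we identify $D$ with $K$. Since $H_k$ is a positive constant, \ref{Minkowski}(1), \eqref{flux} and \eqref{disc} give
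\[
\int_Mz\,\frac{H_{k-1}}{H_k}\le(n+1)\int_Xz+\int_Kq_{R_2}\le(n+1)\int_Xz+\frac{\omega_nR_2^{n+2}}{n+2}.
\]
On the other hand $\bm{\delta}(p)\ge R_1-|p|$ for $|p|\le R_1$. So Theorem \ref{HK} and \eqref{disc} give
\[
\int_M\frac z{H_1}\ge(n+1)\int_Xz+\frac{\omega_nR_1^{n+2}}{n+2}.
\]
We subtract the second inequality from the first and use \eqref{Newton}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(b)}]
As above, $A\in\mathcal{G}_k$ and $M$ is a face of a drop $X$. Let $c$ be the value of $\nu\bullet e$ on $\partial M$. By \ref{Minkowski}(2), the divergence theorem and \ref{capillary HK},
\[
\int_M(1-c\,\nu\bullet e)\frac{H_{k-1}}{H_k}=\int_Mf\bullet\nu=(n+1)\Haus{n+1}(X)\le\int_M\frac{1-c\,\nu\bullet e}{H_1}.
\]
Since $|c|<1$, it follows from \eqref{Newton} that $\mathring A=0$. We conclude by \ref{umbilic}.
\end{proof}

We now turn to hypersurfaces which are allowed to cross $\Pi$. We attach to the boundary a long tube with convex horizontal slices, fill, and remove the tube. The transversality argument at the start of the proof is the one of \cite{Rosenberg} and \cite{AM}.

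\begin{Lemma}\label{convex boundary}
Suppose $2\le k\le n$, $K$ is a regular convex body in $\Pi$, and $f:M\to\Real{n+1}$ is a connected hypersurface with constant $H_k$ which maps $\partial M$ diffeomorphically onto $\partial K$. Suppose $f(M)\not\subseteq\Pi$ and choose $\nu$ as in \ref{admissible}.

Then, after possibly reflecting in $\Pi$, the map $f$ extends to an immersion $F:X\to\Real{n+1}$ of a compact connected $(n+1)$-manifold with corners, with two faces $M$ and $D$, such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\nu$ is the exterior normal along $M$, and $f$ is transversal to $\Pi$ along $\partial M=\partial D$;
\item $F$ maps $D$ diffeomorphically onto $K$, and $z>0$ on $U\setminus D$ for some neighbourhood $U$ of $D$ in $X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\eta$ be the exterior normal of $K$ in $\Pi$. On the tangent spaces of $\partial M$, the second fundamental form of $f$ is $\nu\bullet\eta$ times that of $\partial K$. Its trace is positive by \ref{admissible}, so $\nu\bullet\eta>0$. Thus $f$ is transversal to $\Pi$ along the connected manifold $\partial M$, and we may assume that $z>0$ at the interior points close to $\partial M$.

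For some $\epsilon>0$, a collar of $\partial M$ is then embedded as the union of the sets $\partial K_t\times\{t\}$, $0\le t\le\epsilon$, where $(K_t)$ is a smooth family of regular convex bodies with $K_0=K$. Fix $L>\max_M|z|$. The support functions of regular convex bodies form a convex set of smooth functions which is open in the $C^2$ topology. So we can extend the family smoothly to $-L-2\le t\le\epsilon$.

Let $N$ be obtained by attaching to $M$ the tube formed by the sets $\partial K_t\times\{t\}$ with $t\le0$. Since $\nu\bullet\eta>0$, the field $\nu$ extends as the exterior normal of the tube, and $N$ is horizontally mean convex. Let $F:\hat X\to\{z>-L-1\}$ be given by \ref{filling}, and put
\[
W=\{(p,t):p\in K_t,\ -L\le t\le\epsilon\}.
\]

We construct a section over $W$. By \ref{counting}, $F$ maps $\hat X\cap\{z=-L\}$ diffeomorphically onto the bottom of $W$. Choose a height preserving diffeomorphism $h:K\times[-L,\epsilon]\to W$, and lift each curve $h(p,\cdot)$ starting from the bottom. The lateral boundary of $W$ lifts to the corresponding part of $\partial\hat X$, and $\nu$ is the exterior normal of both $W$ and $\hat X$. Hence for $p$ close to $\partial K$ the whole curve lifts, and it stays in the interior of $\hat X$ if $p\notin\partial K$.

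Since $F$ is proper, every other curve lifts until it meets $\partial\hat X$. The height at which this happens is lower semicontinuous in $p$ by (L2). So, if it happens for some interior point $p$ of $K$, there is a least such height, and all curves lift up to it. The lifts depend continuously on $p$, being integral curves of a smooth vector field. We thus obtain a horizontal $n$-disc in $\hat X$ whose centre lies on $\partial\hat X$. At the centre the tangent hyperplane of $N$ is horizontal and $A\le0$, a contradiction.

Therefore we have a section $\sigma:W\to\hat X$, and its image is open and closed in $\hat X\cap\{-L\le z\le\epsilon\}$. We define
\[
X=\big(\hat X\cap\{z\ge-L\}\big)\setminus\sigma(W\cap\{z<0\}),\qquad D=\sigma(K\times\{0\}).
\]
Every component of $X$ is compact and immersed in $\Real{n+1}$, so it has nonempty boundary. As $\partial X=M\cup D$ is connected, so is $X$.
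\end{proof}

The next proof uses Alexandrov's moving planes inside $X$. We follow Korevaar \cite{Kor} for the equation $H_k=\text{const}$, and Korevaar, Kusner and Solomon \cite{KKS} for the use of midpoints of chords.

\begin{Theorem}\label{half space}
Under the hypotheses of \ref{convex boundary}, suppose that $K$ is symmetric with respect to $\{x_i=0\}$ for $i=1,\dots,n$. Then $f$ is an embedding, and $f$ or its mirror image rests on $\Pi$.
\end{Theorem}

\begin{proof}
Let $X$ be given by \ref{convex boundary}. Notice that $D$ is a connected component of $X\cap\{z=0\}$.

Let $w$ be one of the vectors $\pm e_1,\dots,\pm e_n$ and put $u=F\bullet w$. A \emph{chord} is a nondegenerate straight segment in $X$, parallel to $w$, with both endpoints in $M$. Its \emph{level} is the value of $u$ at its midpoint. A limit of chords is either a chord or a point of $M$ at which $w$ is tangent to $M$; the level of such a point is the value of $u$ there. If a limit of chords meets $D$, then it lies in $D$, and its level is $0$ by the symmetry and the strict convexity of $K$.

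\medskip
\textbf{Claim.} \emph{No chord has positive level.}

Suppose that the supremum $m$ of the levels is positive. Let $y$ be an interior point of $X$ with $u(y)>m$. The maximal segment through $y$ parallel to $w$ does not meet $D$, so it is a chord. As its level is at most $m$, it contains the point $\mathcal{R}(y)$ obtained by moving $y$ a distance $2(u(y)-m)$ in the direction $-w$. Passing to limits, and setting $\mathcal{R}(y)=y$ if $u(y)=m$, we obtain a continuous map
\[
\mathcal{R}:X\cap\{u\ge m\}\to X
\]
which in the charts given by $F$ is the reflection in $\{x\bullet w=m\}$.

Consider a limit of chords which has level $m$. It is disjoint from $D$. Suppose first that it is a chord, with endpoints $x$ and $\mathcal{R}(x)$. The reflection of a neighbourhood of $x$ in $M$ lies on the inner side of $M$ near $\mathcal{R}(x)$, and touches it there with the same normal. Write both as graphs over the common tangent hyperplane. They have the same constant $H_k$, and their shape operators lie in the convex cone $\mathcal{G}_k$, where $T_{k-1}$ is positive definite. So near the contact point the difference of the two functions solves a linear uniformly elliptic equation with bounded coefficients. By the strong maximum principle, $\mathcal{R}$ maps a neighbourhood of $x$ in $M$ onto a neighbourhood of $\mathcal{R}(x)$ in $M$.

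Suppose next that the limit is a point $x$. Then $u(x)=m$ and $w$ is tangent to $M$ at $x$. Near $x$ we compare $M\cap\{u\le m\}$ with the reflection of $M\cap\{u\ge m\}$, as graphs over a half of the tangent hyperplane. They are ordered and tangent at $x$. By Hopf's boundary lemma they coincide near $x$.

Let $S=\{x\in M:u(x)>m,\ \mathcal{R}(x)\in M\}$. By compactness there is a limit of chords with level $m$, so the two cases show that $S\neq\varnothing$. They also show that the compact set $\Clos S\cup\mathcal{R}(\Clos S)$ is open in $M$ and disjoint from $\partial M$. This contradicts the connectedness of $M$ and proves the Claim.

\medskip
If $u>0$ and $\nu\bullet w<0$ at a point of $M$, then a chord of positive level starts at that point in the direction $w$. Hence the Claim implies $x_i\,(\nu\bullet e_i)\ge0$ on $M$ for $i=1,\dots,n$. So the vector field $-(x',0)$ points weakly into $X$ along $M$, and it is tangent to $D$. Its flow $\psi_t$ therefore maps $X$ into $X$ for $t\ge0$, and it covers $(x',z)\mapsto(\exp(-t)x',z)$. As $t\to\infty$ it converges uniformly to a continuous map $\psi:X\to F^{-1}(\mathbf{R}e)$ which preserves $z$.

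The set $\psi(X)$ is compact and connected, so it is a vertical segment in $X$, and $z$ is injective on it. It contains the point $o\in D$ with $F(o)=0$. Since $z\ge0$ near $o$, this is its lowest point. Thus $z\ge0$ on $X$. If $z(y)=0$, then $\psi(y)=o$, so $y$ is joined to $o$ within $X\cap\{z=0\}$, and $y\in D$. This shows that $f$ rests on $\Pi$.

Finally, if $F(y_1)=F(y_2)$, then $\psi(y_1)=\psi(y_2)$. By the local injectivity of $F$ we have $\psi_t(y_1)=\psi_t(y_2)$ for large $t$. Hence $y_1=y_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(a)}]
We may assume that $f(\partial M)$ is the sphere of radius $R$ about $0$ in $\Pi$. If $f(M)\subseteq\Pi$, then $f$ is a diffeomorphism onto the disc by \ref{counting}. Otherwise, by \ref{half space} we may assume that $f$ rests on $\Pi$. Theorem \ref{stability} with $R_1=R_2=R$ gives $\mathring A=0$, and we conclude by \ref{umbilic}.
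\end{proof}

\begin{Remark}
Once Theorem \ref{half space} is available, the last step for an exactly round boundary could also be taken from \cite{AM}. Theorem \ref{stability} gives more. For example, up to a reflection, \eqref{stability eq} holds for every nonplanar connected hypersurface with constant $H_k$, $k\geq 2$, which spans an ellipsoid of $\Pi$ with semiaxes between $R_1$ and $R_2$.
\end{Remark}

\section{Convex bodies}

As in \cite{San}, the covering argument does not need smoothness. We use the following facts on a convex body $K\subseteq\Real{n+1}$.

The support measures $\Theta_j(K,\cdot)$ are concentrated on the pairs $(x,v)$ with $x\in\partial K$ and $v$ an exterior unit normal at $x$. They are locally determined and weakly continuous in $K$, see \cite[4.2]{SchBook}. Their projections to $\partial K$ are the curvature measures $C_j(K,\cdot)$, normalized so that $C_{n-k}(K,\cdot)$ has density $H_k$ with respect to $C_n(K,\cdot)=\Haus{n}\llcorner\partial K$ when $K$ is smooth. In general, the absolutely continuous part of $C_{n-k}(K,\cdot)$ has density $H_k$, computed from the pointwise principal curvatures $\kappa_i$, which exist almost everywhere \cite[Hilfssatz 3.6]{Sch79}.

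For each $\epsilon>0$ the normal $\nu$ is unique and Lipschitz on the set of boundary points which belong to a closed ball of radius $\epsilon$ contained in $K$; see the proof of \cite[Lemma 5.1]{San}. Almost everywhere on this set, its approximate differential has eigenvalues $\kappa_i$.

\begin{Theorem}\label{convex}
Suppose $1\le k\le n$, $\lambda>0$, $R>0$ and $K\subseteq\Half$ is a convex body with $K\cap\Pi=\Pi\cap\mathbf{B}(0,R)$. If
\[
C_{n-k}(K,B)=\lambda\,C_n(K,B)\qquad\text{for every Borel set $B\subseteq\{z>0\}$},
\]
then $K$ is the intersection of a ball with $\Half$.
\end{Theorem}

\begin{proof}
Let $M=\partial K\cap\{z>0\}$ and $D=K\cap\Pi$. Integrating \eqref{div} over smooth approximations of $\partial K$ we obtain
\[
\int z\,dC_{n-k+1}(K,\cdot)=\int Y_R(x)\bullet v\;d\Theta_{n-k}(K,\cdot)(x,v).
\]
The field $Y_R$ vanishes on $\partial D$, and $C_{n-k}(K,\cdot)$ vanishes on $D\setminus\partial D$. So the right hand side equals $\lambda\int_MY_R\bullet\nu$. Almost everywhere on $M$ we have $H_k=\lambda$ and $1/H_1\le H_{k-1}/\lambda$. Using the divergence theorem as in \eqref{flux}, and then \eqref{disc}, we infer
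\begin{equation}\label{convex eq}
\int_M\frac z{H_1}\le\int_MY_R\bullet\nu=(n+1)\Big(\int_Kz+\frac12\int_D\bm{\delta}^2\Big).
\end{equation}

For $x\in M$ with a unique normal, let $\rho(x)$ be the supremum of the numbers $r\ge0$ such that $\Half\cap\mathbf{B}(x-r\nu(x),r)\subseteq K$. Then $\rho\le1/\kappa_n\le1/H_1$ almost everywhere. Define $G$, $\Lambda$ and $\Phi$ as in the proof of \ref{HK}, with $X=K$. Inflating the sets $E_\zeta$ inside $K$ until they touch $M$, we see that the image of the injective map $\Lambda$ is contained in $\Phi(\{(x,r):0<r\le\rho(x)\})$. We apply the area formula on countably many sets where $\nu$ is Lipschitz, and obtain
\[
\int_Kz+\frac12\int_D\bm{\delta}^2\le\int_Mz\int_0^{\rho}(1-rH_1)^n\,dr\le\frac1{n+1}\int_M\frac z{H_1}.
\]
By \eqref{convex eq} equality holds throughout. Hence, almost everywhere on $M$, we have $\rho=1/H_1$ and all the $\kappa_i$ are equal. Thus $\kappa_i=\lambda^{1/k}$ and $\rho=\lambda^{-1/k}$ almost everywhere.

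Taking limits, we see that every $x\in M$ belongs to a closed ball of radius $\min\{\lambda^{-1/k},z(x)/2\}$ contained in $K$. Therefore $\nu$ is locally Lipschitz on $M$. The map $x-\lambda^{-1/k}\nu(x)$ has vanishing differential almost everywhere, so it is constant on the connected set $M$. Hence $M$ lies in a sphere, and the conclusion follows.
\end{proof}

\end{document}
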